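\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PP}{\mathbb{P}^1}

\title{Twistor spaces of singular hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the singular Ricci flat metric in any K\"ahler class on a compact symplectic variety has a twistor space. Each rotated complex structure makes the metric completion into a compact K\"ahler symplectic variety, and these form a locally trivial family over $\PP$. The main estimate is a pointwise Hessian bound up to the singular set, which also shows that the metric is locally bi-Lipschitz to its tangent cones. We deduce the global Torelli theorem and the surjectivity of the period map for all primitive symplectic varieties.
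\end{abstract}

\maketitle

\section{Introduction}

On a compact K\"ahler manifold with a holomorphic symplectic form, the Ricci flat metrics given by Yau's theorem~\cite{Yau} are hyperk\"ahler. Such a metric has a two-sphere of compatible complex structures, which fit together into a holomorphic family over $\PP$, the twistor space~\cite{HKLR}. This is the main way in which the metric enters the complex geometry of these manifolds. It underlies Huybrechts' proof of the surjectivity of the period map~\cite{Huy1} and Verbitsky's global Torelli theorem~\cite{Ver}.

Singular symplectic varieties, in the sense of Beauville~\cite{Bea}, are among the building blocks of K\"ahler spaces with trivial canonical class (see Bakker-Guenancia-Lehn~\cite{BGL}). By Eyssidieux-Guedj-Zeriahi~\cite{EGZ} they carry singular Ricci flat metrics, and so their regular sets have twistor spaces. The construction says nothing about the singular set, and it is not clear that a rotated complex structure on the regular set comes from a compact complex space at all. For quotient singularities one can work in orbifold charts (see Fujiki~\cite{Fuj} and Menet~\cite{Men}). In general twistor deformations have not been available, and Bakker-Lehn~\cite{BL} developed the moduli theory of symplectic varieties using ergodic theory in their place.

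Our starting point is the conjecture of Sz\'ekelyhidi~\cite{Sz}, that the metric completion of a singular K\"ahler-Einstein metric is a non-collapsed RCD space homeomorphic to the underlying variety. He proved this under an approximation hypothesis. Fu-Guo-Song~\cite{FGS} treated dimension three, and Guo-Song-Sturm~\cite{GSS} recently proved the general case. In particular the metric determines the underlying topological space, so there is only one candidate for the twistor space. In this paper we show that this candidate has all of the expected properties, with no assumption on the singularities or on the K\"ahler class.

\begin{definition}\label{defn:hk}
A \emph{singular hyperk\"ahler space} is a connected compact normal K\"ahler space $X$ with klt singularities, together with the following data.
\begin{enumerate}
\item[(a)] A current $\omega_1$ in a K\"ahler class, with bounded local potentials, which restricts to a smooth Ricci flat K\"ahler metric $g$ on $X^{reg}$.
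\item[(b)] Parallel orthogonal complex structures $I_1$, $I_2$, $I_3=I_1I_2$ on $X^{reg}$, where $I_1$ is the given one.
\end{enumerate}
\end{definition}

We write $\omega_a=g(I_a\cdot,\cdot)$. The holomorphic symplectic form $\sigma=\omega_2+\sqrt{-1}\omega_3$ extends to resolutions by Kebekus-Schnell~\cite{KS}, so $X$ is a symplectic variety. Conversely, every K\"ahler class on a compact symplectic variety gives such a structure. The metric exists by \cite{EGZ,Pau}, and the symplectic form is parallel by the Bochner principle of Claudon-Graf-Guenancia-Naumann~\cite{CGGN}.

Identify $\PP$ with the sphere of complex structures $I_\zeta=\sum c_aI_a$, where $|c|=1$, and write $\omega_\zeta$ for their K\"ahler forms. Let $Z^\circ=X^{reg}\times\PP$ be the twistor space of the regular set. We set $Z=X\times\PP$ as a topological space, and we let $\mathcal O_Z$ be the sheaf of continuous functions that are holomorphic on $Z^\circ$. Our main result is the following.

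\begin{thm}\label{thm:main}
Let $X$ be a singular hyperk\"ahler space.
\begin{enumerate}
\item $(Z,\mathcal O_Z)$ is a normal complex space with regular set $Z^\circ$, and $Z\to\PP$ is a locally trivial holomorphic family. The local trivializations can be chosen to be symplectic and bi-Lipschitz on the fibers.
\item Every fiber $X_\zeta$ is a compact K\"ahler symplectic variety, and $\omega_\zeta$ is the singular Ricci flat metric in a K\"ahler class on $X_\zeta$.
\end{enumerate}
\end{thm}

Local triviality has its usual meaning from deformation theory: near each of its points, $Z$ is isomorphic over $\PP$ to a product. The proof rests on estimates for the metric near the singular set, which give the following description.

\begin{thm}\label{thm:local}
Let $X$ be a singular hyperk\"ahler space.
\begin{enumerate}
\item There are $C,r_0>0$ such that if $p\in X^{reg}$, $r\le r_0$ and $u$ is harmonic on $B(p,r)$, then $|\nabla^2u|(p)\le Cr^{-2}\sup|u|$.
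\item The tangent cone at each $x\in X$ is unique. There is a homeomorphism from a neighborhood of $x$ to a neighborhood of the vertex, whose bi-Lipschitz constant on $B(x,r)$ tends to $1$ as $r\to0$.
\item For every $\zeta$, the real dimension of the symplectic leaf of $X_\zeta$ through $x$ equals the dimension of the Euclidean factor of the tangent cone at $x$. In particular the metric singular strata are analytic subsets in all of the complex structures $I_\zeta$.
\end{enumerate}
\end{thm}

Part (2) fails for general singular K\"ahler-Einstein metrics, since the tangent cone need not be locally homeomorphic to the space (see Donaldson-Sun~\cite{DS}). Asymptotics to the cone were obtained by Hein-Sun~\cite{HS} for a class of isolated smoothable singularities, and at the level of potentials by Chiu-Sz\'ekelyhidi~\cite{CSz} for certain non-isolated ones. Namikawa-Odaka~\cite{NO} studied the tangent cones of smoothable symplectic varieties in connection with Kaledin's conjecture that symplectic singularities are conical. That conjecture was then proved in \cite{XZ}. We do not use these results.

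As an application, let $\mathfrak M$ be a connected component of the moduli space of marked primitive symplectic varieties, taken with respect to locally trivial deformations. Let $P:\mathfrak M\to\mathcal D$ be its period map. The definitions are recalled in Section~\ref{sec:torelli}.

\begin{thm}\label{thm:torelli}
The map $P$ is surjective, and it is injective over the Mumford-Tate general periods. Two points of $\mathfrak M$ with the same period correspond to bimeromorphic varieties.
\end{thm}

Bakker-Lehn~\cite{BL} proved this for $b_2\ge5$, except that the image of $P$ was allowed to miss countably many periods if the singularities are not $\mathbb Q$-factorial and terminal. Menet~\cite{Men} proved it for irreducible symplectic orbifolds.

Let us outline the proofs. The main difficulty is that we have no pseudoconvex neighborhoods of the singular points for the rotated complex structures. The RCD property provides approximations $b$ of half the squared distance for which $T=\nabla^2b-g$ is small in $L^2$. We need $T$ to be small pointwise, so that $b$ is plurisubharmonic for every $I_\zeta$.

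This is shown in Section~\ref{sec:hessian}, after some background in Section~\ref{sec:background}. On a hyperk\"ahler manifold $T$ is determined by its three Hermitian parts, and each of these is the curl of a harmonic vector field. On a Ricci flat cone such fields grow at least linearly modulo gradients, a fact going back to Cheeger-Tian~\cite{CT} (see also \cite{HS}). This is exactly borderline for a pointwise bound on the curl, so we need the errors at the different scales to be summable. The new ingredient is an integral identity coupling the three fields, which forces them to decay cubically, up to errors that are linear in the drop of the volume ratio. Summability then follows from the Bishop-Gromov inequality.

In Section~\ref{sec:twistor} we use the resulting convex functions to solve a $\bar\partial$-equation on $Z^\circ$. This gives a holomorphic lift of $\partial/\partial\zeta$ which is Lipschitz on the fibers, and whose flow trivializes $Z$. We complete the proof of Theorem~\ref{thm:local} in Section~\ref{sec:cones}, and prove Theorem~\ref{thm:torelli} in Section~\ref{sec:torelli}.

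\section{Background}\label{sec:background}

Throughout, $X$ is a singular hyperk\"ahler space of real dimension $N=4n$, and $\Sigma=X\setminus X^{reg}$. Tensors are defined, estimated and integrated on the regular set. The word ``locally'' refers to the topology of $X$, so that local bounds hold up to $\Sigma$. For a vector field $Y$ we view $\nabla Y$ as an endomorphism, with symmetric part $\nabla^+Y$ and skew part $\nabla^-Y$.

\subsection{The RCD property}

We use the following case of Guo-Song-Sturm~\cite[Corollaries 1.1 and 1.2]{GSS}.

\begin{thm}\label{thm:GSS}
The metric completion of $(X^{reg},g)$ is a non-collapsed $RCD(0,N)$-space, homeomorphic to $X$. The points with Euclidean tangent cone are exactly those of $X^{reg}$, and $\dim_{\mathcal H}\Sigma\le N-4$.
\end{thm}

We identify $X$ with this completion. We then have the Bishop-Gromov, Sobolev and mean value inequalities, as well as the following standard facts.

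\begin{itemize}
\item If $d$ is the distance from a point, then $\Delta(d^2/2)\le N$ as measures~\cite{Gig}. There are cutoff functions with scale invariant bounds for their gradients and Laplacians~\cite{MN}.
\item Weak solutions of $\Delta u=f$ with $f$ bounded satisfy the usual interior gradient estimate~\cite{Jia}.
\item Volume is continuous under non-collapsed convergence. If the volume ratio at a point is constant up to radius $2R$, then the $R$-ball is a ball in a metric cone. Points of volume density $1$ have Euclidean tangent cones~\cite{DPG1,DPG2}.
\item Along a convergent sequence of spaces, uniformly bounded solutions of $\Delta u=c$ subconverge locally uniformly and strongly in $W^{1,2}_{loc}$. Each harmonic function on a ball in the limit is, on any smaller ball, a limit of harmonic functions~\cite{AH}.
\end{itemize}

Fix $s<4$. Covering $\Sigma$ by balls with $\sum r_j^{N-s}$ small, we obtain Lipschitz functions $0\le\chi_i\le1$, with compact support in $X^{reg}$, such that
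\begin{equation}\label{eq:cutoff}
\chi_i\to1\ \text{ on }X^{reg},\qquad \|\nabla\chi_i\|_{L^s}\to0.
\end{equation}
It follows that $\int\dv Y=0$ whenever $Y$ is an $L^2$ vector field with integrable divergence, which is Lipschitz on compact subsets of $X^{reg}$. This justifies the integrations by parts in Section~\ref{sec:hessian}. It also follows, as in \cite[Section 2]{Sz}, that bounded solutions and subsolutions of $\Delta u=c$ on the regular set extend across $\Sigma$ as weak solutions and subsolutions. The next lemma holds on $X$, and on the product of $X$ with a flat torus.

\begin{lemma}\label{lem:remove}
Let $v\ge0$ be continuous and subharmonic on the regular part of an open set $U$. If $v\in L^q_{loc}(U)$ for some $q>2$, then $v$ is locally bounded.
\end{lemma}

\begin{proof}
We can assume $v\ge1$. Choose $a>0$ with $q>2(1+a)$, and let $\psi$ be a cutoff function in $U$. For $k\ge0$ and $L>1$, test $\Delta v\ge0$ against $(\psi\chi_i)^2v^a\min(v,L)^k$. The terms involving $\nabla\chi_i$ are bounded by $C_{k,L}\int\psi^2|\nabla\chi_i|^2v^{1+a}$. This tends to zero by H\"older's inequality and \eqref{eq:cutoff}, with $s$ close to $4$. For $w=v^{(1+a)/2}\min(v,L)^{k/2}$ we are left with
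\[
\int\psi^2|\nabla w|^2\le C(1+k)^2\int|\nabla\psi|^2w^2,
\]
where $C$ depends only on $a$. Moser iteration gives the result.
\end{proof}

\subsection{Harmonic fields}

\begin{definition}
A \emph{harmonic field} on an open set $U\subset X$ is a locally bounded vector field $A$, smooth on $U\cap X^{reg}$, such that $\dv A=0$ and $\nabla^*\nabla A=0$.
\end{definition}

Since $\Delta|A|^2=2|\nabla A|^2$, the $L^2$-norm of a harmonic field on a ball controls both $\sup|A|$ and $\|\nabla A\|_{L^2}$ on a smaller ball. If $\Delta u$ is constant, then each $I_a\nabla u$ is a harmonic field, and so is $\nabla u$ if $\Delta u=0$.

The next lemma says that the three K\"ahler forms have bounded local primitives. The local exactness of $\sigma$ is well known (see Kaledin~\cite{Kal}).

\begin{lemma}\label{lem:primitive}
Near each $x\in X$ there are harmonic fields $\Lambda_a$ with $\nabla^-\Lambda_a=I_a$, or equivalently $d\Lambda_a^\flat=2\omega_a$, for $a=1,2,3$.
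\end{lemma}

\begin{proof}
Since $g$ is Ricci flat and $\omega_a$ is parallel, it is enough to find bounded coclosed primitives. A bounded local potential $\varphi$ of $\omega_1$ has constant Laplacian, so it is Lipschitz. For $a=1$ we can therefore use a multiple of $d^c\varphi$.

Let $\pi$ be a projective resolution of a neighborhood of $x$, and let $F=\pi^{-1}(x)$. The singularities are rational, so by the exponential sequence $H^2(F,\mathbb C)$ is spanned by Chern classes of line bundles. Its mixed Hodge structure is then pure of type $(1,1)$, and so it injects into the cohomology of a resolution of $F$. There the class of $\pi^*\sigma$ has both type $(1,1)$ and type $(2,0)$, so it vanishes.

Hence $\pi^*\sigma=d\theta$ near $F$. The form $\theta^{0,1}$ is $\bar\partial$-closed, and since $R^1\pi_*\mathcal O=0$ we can arrange that it vanishes. Then $\theta$ is holomorphic, and in particular it is coclosed on the regular set. The Chern-Levine-Nirenberg inequality, applied to $\sqrt{-1}\theta\wedge\bar\theta\wedge\pi^*\omega_1^{2n-1}$, gives $|\theta|\in L^2_{loc}$. Since $g$ is Ricci flat, $\log|\theta|$ is subharmonic, and Lemma~\ref{lem:remove} applies to $|\theta|^{1/2}$. The real and imaginary parts of $\theta$ are the required primitives of $\omega_2,\omega_3$.
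\end{proof}

\subsection{Flows of Lipschitz vector fields}

\begin{lemma}\label{lem:flow}
Let $Y_t$, for $t\in[0,1]$, be a smooth family of vector fields on $X^{reg}$ with $|Y_t|+|\nabla Y_t|\le L$. Then its flow $\Phi_t$ is defined on all of $X^{reg}$, and extends to an $e^{Lt}$-bi-Lipschitz homeomorphism of $X$ preserving $X^{reg}$.
\end{lemma}

\begin{proof}
Where the flow is defined, $d\Phi_t$ and its inverse have norm at most $e^{Lt}$. Let $O\subset X^{reg}$ be the open set of points whose trajectories exist up to time $1$. Given $\eta>0$, cover $\Sigma$ by finitely many balls $B(y_j,r_j)$ with $\sum r_j^{N-2}<\eta$. Let $0\le\beta_j\le1$ be $r_j^{-1}$-Lipschitz, equal to $1$ on $B(y_j,2r_j)$, and zero outside $B(y_j,3r_j)$. Define
\[
\psi(y)=\Big(1-\sum_j\beta_j(y)-\sum_j\frac L{r_j}\int\beta_j(\Phi_ty)\,dt\Big)_+,
\]
integrating over the interval of existence. If the trajectory of $y$ meets some $B(y_j,r_j)$, then $\psi(y)=0$. So $\psi$ has compact support in $O$. The bounds on $d\Phi_t$ give $\|1-\psi\|_{L^1}+\|\nabla\psi\|_{L^1}\le C\eta$.

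Letting $\eta\to0$ shows that $O$ has full measure. It also shows that if $f$ is $1$-Lipschitz, then $f\circ\Phi_1$ has a weak gradient on $X^{reg}$ bounded by $e^L$, and so it is $e^L$-Lipschitz. Taking $f$ to be distance functions, we find that $\Phi_1$ extends to an $e^L$-Lipschitz map of $X$. The same applies to the flow between any two times $s,t$, in either direction, and we obtain $e^{L|t-s|}$-bi-Lipschitz homeomorphisms.

It follows that the volume density is continuous along each trajectory. If a trajectory from a regular point reached $\Sigma$, then the first such point would have density $1$, contradicting Theorem~\ref{thm:GSS}.
\end{proof}

\section{The Hessian estimate}\label{sec:hessian}

By compactness we can rescale $g$ so that $X$ has diameter at least $1000$, and each ball of radius $100$ carries uniformly bounded fields $\Lambda_a$ as in Lemma~\ref{lem:primitive}. Fix $p\in X$, and let $d=d(p,\cdot)$. Constants $C$ in this section depend on $X$, but not on $p$ or on the scale.

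Let $V(r)$ be the ratio of the volume of $B(p,r)$ to that of a Euclidean $r$-ball. For integers $t\ge0$ we define
\[
\delta_t=V(50\cdot2^{-t})-V(100\cdot2^{-t})\ge0,\qquad\text{so that}\quad\sum_t\delta_t\le1.
\]
Working \emph{at scale $t$} means that we multiply $g$ by $4^t$. We then write $B_\rho$ for the $\rho$-ball around $p$.

\subsection{Approximating the distance function}

At scale $t$, let $b_t$ solve $\Delta b_t=N$ with $b_t-d^2/2\in W^{1,2}_0(B_{50})$. When we change scales, we multiply $b_t$ by the same factor as the metric. The vector field $\nabla b_t$ and the endomorphism
\[
T_t=\nabla^2b_t-\mathrm{Id}
\]
are then unchanged. Let $E_t=\frac12|\nabla b_t|^2-b_t$. Dropping the subscript, Ricci flatness gives
\begin{equation}\label{eq:T}
\operatorname{tr}T=0,\qquad\dv T=0,\qquad\nabla E=T\nabla b,\qquad\Delta E=|T|^2.
\end{equation}
Such functions go back to Cheeger-Colding~\cite{CC}. As in Cheeger-Jiang-Naber~\cite{CJN}, it is important to have estimates that are linear in $\delta_t$.

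\begin{lemma}\label{lem:b}
We have $\delta_{t+1}\le C\delta_t$. At scale $t$ we have $|b_t|+|\nabla b_t|\le C$ on $B_{40}$, and
\[
\|b_t-d^2/2\|_{W^{1,1}(B_{50})}+\int_{B_{30}}\big(|E_t|+|T_t|^2\big)+\sup_{B_{20}}|b_{t+1}-b_t|\le C\delta_t .
\]
\end{lemma}

\begin{proof}
The positive measure $\mathfrak m=N-\Delta(d^2/2)$ satisfies $\mathfrak m(B_\rho)=-c_N\rho^{N+1}V'(\rho)$ for almost every $\rho$, as one sees by testing against functions of $d$. Since the left side is monotone in $\rho$, we get $\mathfrak m(B_{50})\le C\delta_t$ and $\delta_{t+1}\le C\delta_t$.

The function $w=b_t-d^2/2$ solves $\Delta w=\mathfrak m$ with zero boundary values. Testing against truncations of $w$ gives $\int_{|w|<k}|\nabla w|^2\le Ck\delta_t$ for all $k>0$. With the Sobolev inequality this implies the usual estimate for measure data, $\|w\|_{W^{1,1}}\le C\delta_t$.

The bounds for $b_t$ and $\nabla b_t$ follow from the maximum principle and the gradient estimate. The expression $E$ vanishes for $d^2/2$, so $|E_t|\le C(|w|+|\nabla w|)$ on $B_{40}$. Integrating $\Delta E_t=|T_t|^2$ against a cutoff function with bounded Laplacian gives the bound for $T_t$. Finally $b_{t+1}-b_t$ is harmonic on $B_{25}$, with $L^1$-norm at most $C\delta_t$.
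\end{proof}

Let us define, at scale $t$,
\[
\epsilon_t=\delta_t+\|T_t\|_{L^2(B_8)},\qquad \tau_s=(s-b_t)_+\ \text{ on }B_8.
\]
So far we only know that $\epsilon_t\le C\sqrt{\delta_t}$, and our goal is to show that $\sum\epsilon_t\le C$. If $\delta_t$ is small, then $b_t$ is uniformly close to $d^2/2$ on $B_{30}$. In that case $\tau_s$ has compact support in $B_7$ for $s\le18$, and $\tau_{18}\ge1$ on $B_5$.

\begin{lemma}\label{lem:gauge}
Given $\eta>0$, the following holds if $\delta_t$ is sufficiently small. Let $q$ be harmonic on $B_7$, with $\|q\|_{L^2(B_7)}\le1$ and $\int q\tau_{18}^2=0$. Then there is a harmonic function $u$ on $B_5$ with
\[
\sup|u|\le C,\qquad\|\langle\nabla b_t,\nabla u\rangle-q\|_{L^2(B_4)}\le\eta .
\]
The constant $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence of points and scales with $\delta_t\to0$. After passing to a subsequence, the balls converge to a ball around the vertex $o$ of a cone, the $b_t$ converge to $r^2/2$, and the $q$ converge to a harmonic function $q_\infty$. The mean value property on the cone gives $q_\infty(o)=0$. Using the dilations of the cone, define
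\[
u_\infty(y)=\int_0^1q_\infty(sy)\frac{ds}s .
\]
This function is harmonic, it is uniformly bounded on $B_6$ by the gradient estimate, and $r\partial_ru_\infty=q_\infty$. Approximate it by harmonic functions $u$ along the sequence. Both $u$ and $b_t$ converge strongly in $W^{1,2}_{loc}$ with bounded gradients, so $\langle\nabla b_t,\nabla u\rangle-q\to0$ in $L^2(B_4)$. This is a contradiction.
\end{proof}

\subsection{The growth of harmonic fields}

Let $A$ be a bounded harmonic field on $B_8$ at scale $t$. We measure it using
\[
M_t(A)=\sup_{B_8}|A|,\qquad Q_t(A)=\|\langle A,\nabla b_t\rangle\|_{L^2(B_8)},
\]
\[
H(s)=\int_{B_8}|A|^2\tau_s^2,\qquad h_t(A,s)^2=s^{-N/2-3}H(s).
\]
We write $h_t(A)=h_t(A,18)$, and note that $Q_t(A)+h_t(A)\le CM_t(A)$. The power of $s$ is chosen to make $h_t$ invariant under rescaling. The value $s=18$ at scale $t+1$ corresponds to $s=9/2$ at scale $t$.

Suppose that $\delta_t$ is small and $s\in[9/2,18]$. Abbreviate $M=M_t(A)$ and $Q=Q_t(A)$. Let $\chi=\tau_s^3/3$, and define
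\[
S=\int\chi|\nabla^+A|^2,\qquad K=\int\chi|\nabla^-A|^2 .
\]
We have $\Delta\chi=4s\tau_s-(N+4)\tau_s^2+4\tau_sE$. Integrating $\Delta|A|^2=2|\nabla A|^2$ against $\chi$ gives $K+S=sH'-(N/2+2)H+O(\delta_tM^2)$. In other words
\begin{equation}\label{eq:freq}
s\,\partial_sh_t(A,s)^2=s^{-N/2-3}(K+S-H)+O(\delta_tM^2).
\end{equation}
Since $A$ is divergence free and $g$ is Ricci flat, we also have Yano's formula
\[
\nabla_i\nabla_j(A^iA^j)=|\nabla^+A|^2-|\nabla^-A|^2.
\]
We integrate this against $\chi$, using $\nabla^2\chi=-\tau_s^2(\mathrm{Id}+T)+2\tau_s\,db\otimes db$, to get
\begin{equation}\label{eq:yano}
K-S=H+O(Q^2+\epsilon_tM^2).
\end{equation}
Since $K+S\ge K-S$, these two identities imply
\begin{equation}\label{eq:mono}
h_t(A,9/2)^2\le h_t(A)^2+C(Q^2+\epsilon_tM^2).
\end{equation}

To keep the radial component $Q$ small, we subtract a gradient each time we pass to the next scale. This does not change $\nabla^-A$.

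\begin{lemma}\label{lem:step}
Given $\eta\in(0,1)$, the following holds if $\delta_t$ is sufficiently small. For $A$ as above, let $e=Q+\epsilon_tM$. There is a harmonic function $u$ on $B_5$ such that $A'=A-\nabla u$ satisfies
\begin{align*}
Q_{t+1}(A')&\le\eta Q+C\epsilon_tM,\\
M_{t+1}(A')&\le C(h_t(A)+e),\\
h_{t+1}(A')^2&\le\big(h_t(A,9/2)+Ce\big)^2+C\delta_tM^2.
\end{align*}
The constant $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
Let $q=\langle A,\nabla b_t\rangle$. By \eqref{eq:T} we have $\Delta q=2\langle\nabla A,T\rangle=2\dv(TA)$. In addition $\int q\tau_{18}^2=0$, because $A$ is divergence free. Solving a Dirichlet problem on $B_7$, and adding a constant, we can write $q=q'+q''$. Here $q'$ is harmonic, $\int q'\tau_{18}^2=0$, and $\|q''\|_{L^2(B_7)}\le C\epsilon_tM$.

Apply Lemma~\ref{lem:gauge} to $q'$, with a small multiple of $\eta$. The resulting function satisfies $|\nabla u|\le Ce$ on $B_4$, which is the ball $B_8$ at scale $t+1$. On this ball $b_{t+1}-b_t$ and its gradient are $O(\delta_t)$ by Lemma~\ref{lem:b}. This gives the first and third inequalities. The second follows from $\sup_{B_4}|A|\le C\|A\|_{L^2(B_5)}\le Ch_t(A)$.
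\end{proof}

\subsection{Summability of the errors}

We now use the hyperk\"ahler structure. For a symmetric endomorphism $T$, let $T^a=\frac12(T-I_aTI_a)$ be the part that commutes with $I_a$. The skew part of $I_aT$ is $I_aT^a$.

Conjugation by $I_1,I_2,I_3$ defines an action of the Klein four-group. So there is an orthogonal decomposition $T=T_{(0)}+T_{(1)}+T_{(2)}+T_{(3)}$, in which $T_{(0)}$ commutes with every $I_a$, while $T_{(a)}$ commutes with $I_a$ and anticommutes with the other two. Then $T^a=T_{(0)}+T_{(a)}$, and therefore
\begin{equation}\label{eq:algebra}
|T|^2\le\sum_{a=1}^3|T^a|^2,\qquad\sum_{a=1}^3|T-T^a|^2\le2\sum_{a=1}^3|T^a|^2 .
\end{equation}

\begin{prop}\label{prop:sum}
At each scale $t$ there are harmonic fields $A_{a,t}$ on $B_8$, for $a=1,2,3$, such that $\nabla^-A_{a,t}=I_aT_t^a$ and
\[
\sum_t\Big(\epsilon_t+\sum_aM_t(A_{a,t})\Big)\le C .
\]
\end{prop}

\begin{proof}
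We start with $A_{a,0}=I_a\nabla b_0-\Lambda_a$, which is uniformly bounded and has the required skew derivative. Let $\delta_*>0$ be a small constant, to be chosen. We call $t$ good if $\delta_t\le\delta_*$, so at most $\delta_*^{-1}$ scales are not good. Define
\[
A_{a,t+1}=A_{a,t}'+I_a\nabla(b_{t+1}-b_t),
\]
where $A'_{a,t}$ is given by Lemma~\ref{lem:step} if $t$ is good, and $A'_{a,t}=A_{a,t}$ otherwise. The last term is $O(\delta_t)$, and the identity $\nabla^-A_{a,t}=I_aT^a_t$ is preserved. In this proof $M_t^2,Q_t^2,h_t^2,K,S,H$ denote the sums of the corresponding quantities over $a$.

Fix a good scale, and drop the subscript $t$ from the tensors. Consider the field $Y_a=-I_aA_a$. We have
\[
\nabla Y_a=T^a-I_a\nabla^+A_a .
\]
Both terms are trace free, so $\dv Y_a=0$. Integrating by parts twice using \eqref{eq:T}, we find that
\begin{equation}\label{eq:key}
\int\chi\langle T,\nabla Y_a\rangle=\int\tau_s^2\langle\nabla E,Y_a\rangle=2\int\tau_sE\langle\nabla b,Y_a\rangle=O(\delta_tM_t).
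\end{equation}
Since $I_aT^a$ is skew, $T^a$ is orthogonal to $I_a\nabla^+A_a$. Hence
\[
\langle T,\nabla Y_a\rangle=|T^a|^2-\langle T-T^a,I_a\nabla^+A_a\rangle .
\]
Note that $K=\sum_a\int\chi|T^a|^2$. Summing \eqref{eq:key} over $a$ and using \eqref{eq:algebra}, we get
\[
K\le\sqrt{2KS}+C\delta_tM_t\le\tfrac12K+S+C\delta_tM_t .
\]
It follows that $K+S\ge3(K-S)-C\delta_tM_t$. Together with \eqref{eq:freq} and \eqref{eq:yano} this gives
\[
s\,\partial_sh_t(s)^2\ge2h_t(s)^2-C(Q_t^2+\epsilon_tM_t^2+\delta_tM_t).
\]
Integrating in $s$, we obtain the following improvement of \eqref{eq:mono}:
\[
h_t(9/2)^2\le\tfrac1{16}h_t^2+C(Q_t^2+\epsilon_tM_t^2+\delta_tM_t).
\]

We combine this with Lemma~\ref{lem:step}, using that $\epsilon_t\le C\sqrt{\delta_*}$ and $Q_t\le CM_t$. There is a constant $C_1\ge1$ such that for any $\eta>0$, once $\delta_*$ is small enough, at good scales we have
\begin{align*}
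h_{t+1}&\le\tfrac14h_t+C_1Q_t+\eta M_t+C_\eta\delta_t,\\
Q_{t+1}&\le\eta M_t+C_\eta\delta_t,\\
M_{t+1}&\le C_1(h_t+Q_t)+\eta M_t+C_\eta\delta_t .
\end{align*}
Let $y_t=h_t+4C_1Q_t+(8C_1)^{-1}M_t$, which is comparable to $M_t$. We fix $\eta$ small depending on $C_1$, and this fixes $\delta_*$. Then $y_{t+1}\le\frac12y_t+C\delta_t$ at good scales. At the boundedly many other scales we have $y_{t+1}\le C(y_t+\delta_t)$. Therefore
\[
M_t\le C2^{-t}+C\sum_{j<t}2^{j-t}\delta_j,
\]
and so $\sum M_t\le C$.

Finally, \eqref{eq:algebra} gives $\|T_t\|_{L^2(B_4)}\le\sum_a\|\nabla A_{a,t}\|_{L^2(B_4)}\le CM_t$. The Hessian of the harmonic function $b_{t+1}-b_t$ is $O(\delta_t)$ in $L^2(B_4)$. Hence $\epsilon_{t+1}\le C(M_t+\delta_t)$, which is summable.
\end{proof}

\subsection{Pointwise bounds}

\begin{prop}\label{prop:curl}
If $p\in X^{reg}$, $r\le1$, and $A$ is a harmonic field on $B(p,r)$, then
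\[
|\nabla^-A|(p)\le Cr^{-1}\sup_{B(p,r)}|A| .
\]
\end{prop}

\begin{proof}
Let $t_0$ be the first scale with $8\cdot2^{-t_0}\le r$, and set $A_{t_0}=A$. Call a scale good if Lemma~\ref{lem:step} applies to it with $\eta=1/2$. Let $A_{t+1}=A_t'$ at good scales, and $A_{t+1}=A_t$ otherwise. Write $M_t=M_t(A_t)$, and similarly for $Q_t,h_t,e_t$. We claim that $M_t\le CM_{t_0}$ for all $t\ge t_0$.

The number of scales that are not good is bounded, and $M_{t+1}\le2M_t$ at each of them. It is therefore enough to consider an interval of good scales, starting at some $t_1$. Let $\overline M_t=\max_{t_1\le j\le t}M_j$. Iterating the first inequality of Lemma~\ref{lem:step} gives $e_t\le\gamma_t\overline M_t$, where
\[
\gamma_t=C2^{t_1-t}+C\sum_{t_1\le j\le t}2^{j-t}\epsilon_j .
\]
By Proposition~\ref{prop:sum} we have $\sum\gamma_t\le C$. The third inequality of the lemma, together with \eqref{eq:mono}, gives $h_{t+1}^2\le h_t^2+C\gamma_t\overline M_t^2$. The second one then gives
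\[
\overline M_{t+1}^2\le CM_{t_1}^2+C\sum_{t_1\le j\le t}\gamma_j\overline M_j^2 .
\]
The claim follows from the discrete Gronwall inequality.

As $t\to\infty$, the balls $B_8$ at scale $t$ converge smoothly to a Euclidean ball, because $p$ is a regular point. For large $t$, elliptic estimates give $|\nabla A_t|(p)\le CM_t$. Since $\nabla^-A_t=\nabla^-A$, this completes the proof.
\end{proof}

\begin{cor}\label{cor:hess}
Part (1) of Theorem~\ref{thm:local} holds. In addition we have the following.
\begin{enumerate}
\item[(a)] For every base point $p\in X$, we have $\sum_t\sup_{B(p,7\cdot2^{-t})}|T_t|\le C$.
\item[(b)] Let $Y$ be a locally bounded vector field on an open set, with $\nabla^*\nabla Y=0$. Suppose that $Y,I_1Y,I_2Y,I_3Y$ have constant divergence. Then $\nabla Y$ is locally bounded, in terms of these constants and local bounds for $Y$.
\end{enumerate}
\end{cor}

\begin{proof}
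If $u$ is harmonic, then $I_a\nabla u$ is a harmonic field with skew derivative $I_a(\nabla^2u)^a$. The bound for $\nabla^2u$ follows from Proposition~\ref{prop:curl} and \eqref{eq:algebra}. For (a), we apply Proposition~\ref{prop:curl} to the fields $A_{a,t}$, on unit balls at scale $t$ centered at the regular points of $B_7$.

For (b), work locally with a function $b$ satisfying $\Delta b=N$. After subtracting multiples of $\nabla b$, the fields $Y$ and $I_aY$ become harmonic fields. So $\nabla^-Y$ and the $\nabla^-(I_aY)$ are bounded. It follows that each $(\nabla^+Y)^a$ is bounded, and we use \eqref{eq:algebra} again.
\end{proof}

\section{The twistor space}\label{sec:twistor}

In this section we prove Theorem~\ref{thm:main}. Fix $(x,\zeta_0)\in Z$. We rotate the triple $(I_a)$, and with it the fields $\Lambda_a$, so that $I_1=I_{\zeta_0}$. Note that we do not yet know that this $I_1$ comes from a complex space structure on $X$.

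We recall the description of $Z^\circ$ from \cite{HKLR}. In a suitable coordinate $\zeta$ centered at $\zeta_0$, the closed form
\[
\sigma_\zeta=\sigma+2\zeta\omega_1-\zeta^2\bar\sigma
\]
on $X^{reg}$ is holomorphic symplectic for $I_\zeta$. The bundle $T^{0,1}Z^\circ$ is spanned by $\ker\sigma_\zeta$ and $\partial/\partial\bar\zeta$. Over a disk $D$ we use the Hermitian metric $g+|d\zeta|^2$. Its torsion is bounded, because its fundamental form is a combination of parallel forms with coefficients depending only on $\zeta$. Its Chern-Ricci form is also bounded, because the holomorphic volume form $\sigma_\zeta^n\wedge d\zeta$ has norm depending only on $\zeta$.

\subsection{Solving the $\bar\partial$-equation}

We first show that the singular set does not contribute boundary terms. For a related use of cutoff functions in codimension four, see Hallgren-Sz\'ekelyhidi~\cite{HSz}.

\begin{lemma}\label{lem:density}
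Let $\alpha$ be a $(0,q)$-form on $Z^\circ$ vanishing outside a compact subset of $X\times D$. If $\alpha$, $\bar\partial\alpha$ and $\bar\partial^*\alpha$ are in $L^2$, then $\alpha$ is a $W^{1,2}$-limit of smooth forms with compact support in $Z^\circ$.
\end{lemma}

\begin{proof}
Embed $D$ in a flat torus $\mathbb T$, and let $\mathsf D=\sqrt2(\bar\partial+\bar\partial^*)$ be the Dirac operator of the Ricci flat K\"ahler product $(X^{reg},I_1)\times\mathbb T$. It satisfies $\mathsf D^2=\nabla^*\nabla$.

The bundles of $(0,*)$-forms of $Z^\circ$ and of this product are irreducible Clifford modules for the same metric. For each $\zeta$ they are associated to the $Sp(n)$-frame bundle of $X^{reg}$. A unitary isomorphism between the model Clifford modules is unique up to a scalar, so it commutes with $Sp(n)$, and it can be chosen to depend smoothly on $\zeta$. Under the resulting identification, the operator $\sqrt2(\bar\partial+\bar\partial^*)$ of $Z^\circ$ differs from $\mathsf D$ by a term of order zero. In $Sp(n)$-frames this term depends only on $\zeta$, so it is bounded. It is therefore enough to show that $\mathsf D$ is essentially self-adjoint.

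Suppose that $\beta\in L^2$ and $\mathsf D\beta=\pm\sqrt{-1}\beta$, and let $m=N+2$. In an orthonormal frame whose first vector is parallel to $\nabla|\beta|$, we have
\[
|\nabla|\beta||\le|\nabla_1\beta|\le|\beta|+\sum_{j\ge2}|\nabla_j\beta| .
\]
This implies the refined Kato inequality
\[
\big(1+\tfrac1m\big)|\nabla|\beta||^2\le|\nabla\beta|^2+|\beta|^2=\tfrac12\Delta|\beta|^2 .
\]
Hence $|\beta|^{1-1/m}$ is subharmonic, and $\beta$ is bounded by Lemma~\ref{lem:remove}. Integration by parts now gives $\int\chi_i|\beta|^2\le C\int|\nabla\chi_i||\beta|^2\to0$, so $\beta=0$.
\end{proof}

We apply Corollary~\ref{cor:hess}(a) with base point $x$. Working at a fixed large scale $t$, we obtain a function $b$ on $B_7$ with
\[
|\nabla^2b-g|\le\tfrac12,\qquad|b-d^2/2|\le\tfrac1{10}.
\]
View $b$ as a function on $Z^\circ$. The restriction of $\ddbar b$ to the fibers is uniformly positive and bounded, and its other components are bounded by $C|\nabla b|$. So for a large constant $L$, the function $\rho_0=b+L|\zeta|^2$ has uniformly positive and bounded complex Hessian. The set $\Omega=\{\rho_0<1\}$ is a relatively compact neighborhood of $(x,0)$ in $B_7\times D$.

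\begin{prop}\label{prop:dbar}
Let $\alpha$ be a bounded smooth $\bar\partial$-closed $(0,1)$-form on $\Omega\cap Z^\circ$. Then $\alpha=\bar\partial F$ for a smooth function $F$ on $\Omega\cap Z^\circ$, which lies in $W^{1,2}_{loc}(\Omega)$.
\end{prop}

\begin{proof}
Let $\rho=-\log(1-\rho_0)$, and multiply the Hermitian metric by $e^{2\rho}$, so that $|d\rho|$ is bounded. On each sublevel set of $\rho$, the torsion and the Chern-Ricci form of the new metric are bounded, and $\ddbar\rho$ is uniformly positive.

Choose a convex increasing function $\kappa$ that grows sufficiently fast. Then $\alpha\in L^2(e^{-\kappa(\rho)})$, and the Hermitian Bochner-Kodaira-Nakano inequality \cite[Chapter VII]{Dem} gives
\[
\|\beta\|^2\le\|\bar\partial\beta\|^2+\|\bar\partial^*\beta\|^2
\]
in this weighted space, for all smooth $(0,1)$-forms $\beta$ with compact support in $\Omega\cap Z^\circ$. Such forms are dense, for the graph norm, in the intersection of the domains of $\bar\partial$ and $\bar\partial^*$. To see this we first cut off using functions of $\rho/k$ with $k\to\infty$, and then apply Lemma~\ref{lem:density}.

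H\"ormander's duality argument now gives a solution $F\in L^2_{loc}(\Omega)$, which is smooth on $Z^\circ$. Applying Lemma~\ref{lem:density} to cutoffs of $F$ shows that $F\in W^{1,2}_{loc}(\Omega)$.
\end{proof}

\subsection{Local triviality}

\begin{prop}\label{prop:trivial}
There are a neighborhood $U$ of $x$, a disk $D'$ around $0$, and a homeomorphism $\Psi(y,\zeta)=(\Phi_\zeta(y),\zeta)$ of $X\times D'$ with the following properties.
\begin{enumerate}
\item The $\Phi_\zeta$ are bi-Lipschitz, they preserve $X^{reg}$, and $\Phi_0$ is the identity.
\item $\Psi$ maps $(U\cap X^{reg},I_1)\times D'$ biholomorphically onto an open subset of $Z^\circ$, and $\Phi_\zeta^*\sigma_\zeta=\sigma$ on $U$.
\end{enumerate}
In addition $\omega_1$ has a Lipschitz K\"ahler potential on $U$.
\end{prop}

\begin{proof}
Let $\sigma'_\zeta=\partial\sigma_\zeta/\partial\zeta$, and write $d_X$ for the exterior derivative along $X$. The bounded one-form
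\[
\lambda_0=\Lambda_1^\flat-\zeta\big(\Lambda_2^\flat-\sqrt{-1}\Lambda_3^\flat\big)
\]
satisfies $d_X\lambda_0=\sigma'_\zeta$. Differentiating $\sigma_\zeta(v,w)=0$, for sections $v,w$ of $\ker\sigma_\zeta$, shows that $\sigma'_\zeta$ has no $(0,2)$-part. Hence $\lambda_0^{0,1}$ is $\bar\partial$-closed on $Z^\circ$. By Proposition~\ref{prop:dbar} we can solve $\bar\partial F=\lambda_0^{0,1}$.

The $d\bar\zeta$-component of this equation says that $F$ is holomorphic in $\zeta$. So $\lambda=\lambda_0-d_XF$ depends holomorphically on $\zeta$, it has type $(1,0)$ for $I_\zeta$, and $d_X\lambda=\sigma'_\zeta$.

On a K\"ahler manifold the divergence of a $(1,0)$-form is a constant multiple of the trace of its exterior derivative. Since $\sigma'_\zeta$ is parallel, the divergence of $\lambda$ along $X$ is a smooth function of $\zeta$ alone. As $\lambda_0$ is coclosed and $F$ is holomorphic in $\zeta$, the same is true of the Laplacian of $F$ in the product metric. Since $F\in W^{1,2}_{loc}$, this equation holds weakly across the singular set, and so $F$ is locally Lipschitz. At $\zeta=0$ the form $\lambda_0$ is real, and we obtain $\omega_1=\ddbar\operatorname{Im}F(\cdot,0)$.

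Thus $\lambda$ is locally bounded. On each fiber its exterior derivative is parallel and its divergence is constant, so its real and imaginary parts satisfy the hypotheses of Corollary~\ref{cor:hess}(b). It follows that $\nabla\lambda$ is bounded near $x$, uniformly for small $\zeta$.

Define a vertical $(1,0)$-field $Y$ by $\iota_Y\sigma_\zeta=-\lambda$, and let $W=\partial/\partial\zeta+Y$. Then $|Y|+|\nabla Y|\le C$ on the fibers near $(x,0)$, and
\begin{equation}\label{eq:moser}
\sigma'_\zeta+\mathcal L_Y\sigma_\zeta=0 .
\end{equation}
By \eqref{eq:moser}, the bracket with $W$ preserves the sections of $\ker\sigma_\zeta$. We also have $[\partial/\partial\bar\zeta,W]\in\ker\sigma_\zeta$, because $\lambda$ and $\sigma_\zeta$ are holomorphic in $\zeta$. So $W$ is a holomorphic vector field.

Multiply $Y$ by a function of $b$ which is supported in $\{b<1/2\}$ and equals $1$ near $x$. For small $\zeta$, let $\Phi_\zeta$ be the time one flow of the time dependent field $2\operatorname{Re}(\zeta Y(\cdot,s\zeta))$, where $s\in[0,1]$. By Lemma~\ref{lem:flow} this is an $e^{C|\zeta|}$-bi-Lipschitz homeomorphism of $X$ preserving $X^{reg}$. The map $\Psi$ is a diffeomorphism of $X^{reg}\times D'$, and by equicontinuity it is a homeomorphism of $X\times D'$.

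If $U$ and $D'$ are small, then trajectories starting in $U$ stay in the region where the cutoff equals $1$. There $\Psi(y,\zeta)$ is the flow of $W$ for complex time $\zeta$, starting at $(y,0)$, so it is holomorphic. Finally \eqref{eq:moser}, together with $\iota_{\bar Y}\sigma_\zeta=0$, gives $\Phi_\zeta^*\sigma_\zeta=\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X_\zeta$ denote $X$ with the sheaf of continuous functions that are $I_\zeta$-holomorphic on $X^{reg}$. Let $G\subset\PP$ be the set of $\zeta$ for which this ringed space is a normal complex space with symplectic singularities, whose regular set is $X^{reg}$. The original complex structure lies in $G$.

Given $\zeta_0$, cover $X$ by finitely many of the sets $U$ from Proposition~\ref{prop:trivial}. For $\zeta$ close to $\zeta_0$, the sets $\Phi_\zeta(U)$ still cover $X$. So $X_\zeta$ and $X_{\zeta_0}$ have isomorphic open covers, by isomorphisms respecting $X^{reg}$ and the symplectic forms. It follows that $G$ is open and closed, and hence $G=\PP$.

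The maps $\Psi$ now identify $(Z,\mathcal O_Z)$ locally with the products $U\times D'$. Here we use that on a normal space, a continuous function that is holomorphic on the regular set is holomorphic. This proves (1).

By Proposition~\ref{prop:trivial}, $\omega_\zeta$ has continuous local potentials on $X_\zeta$. Holomorphic functions on $X_\zeta$ are harmonic, so they are locally Lipschitz. This means that $\omega_\zeta$ dominates a multiple of the Euclidean form under local embeddings, so its potentials are strictly plurisubharmonic. By Richberg's regularization, in the form given by Varouchas~\cite{Var}, there is a smooth K\"ahler form on $X_\zeta$ that differs from $\omega_\zeta$ by $\ddbar$ of a continuous function. This proves (2).
\end{proof}

\section{Tangent cones and symplectic leaves}\label{sec:cones}

We now prove the remaining parts of Theorem~\ref{thm:local}. Fix $x\in X$, and consider the functions $b_t$ with base point $x$.

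\begin{proof}[Proof of Theorem~\ref{thm:local}(2)]
For large $t$, let $\psi_t$ be a fixed function of $b_t$ at scale $t$, which equals $1$ on $B_2$ and is supported in $B_3$. Its gradient and Hessian are uniformly bounded at that scale. For a large $t_0$ define
\[
b=b_{t_0}+\sum_{t\ge t_0}\psi_t\,(b_{t+1}-b_t).
\]
On the annulus $B_3\setminus B_{3/2}$ at scale $t$ we have $b=b_t+\psi_t(b_{t+1}-b_t)$. By Lemma~\ref{lem:b} and Corollary~\ref{cor:hess}, we have $|\nabla^2b-g|\le e_t$ there, where $\sum e_t<\infty$. The functions $E_t$ are uniformly Lipschitz on $B_7$ by \eqref{eq:T}, and they tend to zero in $L^1$. It follows that as we approach $x$,
\[
b=(1+o(1))\,d^2/2,\qquad|\nabla b|^2=(2+o(1))\,b .
\]

Let $\Phi_s$ be the flow of $-\nabla b$, cut off away from $x$, given by Lemma~\ref{lem:flow}. It fixes $x$, and each trajectory near $x$ spends a bounded amount of time in each of the annuli above. Therefore there is a function $\eta(r)$, tending to zero with $r$, such that
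\[
e^{-\eta(r)}|v|\le e^s|d\Phi_s(v)|\le e^{\eta(r)}|v|
\]
on $B(x,r)\cap X^{reg}$, for all $s\ge0$.

Define $d_s(y,y')=e^sd(\Phi_sy,\Phi_sy')$. Comparing the lengths of almost minimizing curves in $X^{reg}$, we find for small $r$ that $e^{-\eta(r)}\le d_s/d\le e^{\eta(r)}$ on $B(x,r/10)$. We also find that the image of this ball under $\Phi_s$ contains $B(x,e^{-s-\eta(r)}r/10)$.

Applying the same estimate to the image of the ball shows that $d_{s+s'}/d_s\to1$ as $s\to\infty$, uniformly in $s'\ge0$. So the $d_s$ converge to a distance $d_\infty$ on a fixed ball around $x$. With this distance, the ball is a neighborhood of the vertex in every tangent cone at $x$. Hence the tangent cone is unique, and the identity map has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(3)]
By Kaledin~\cite{Kal}, the complex dimension of the leaf of $X_\zeta$ through $x$ is the rank of the pairing $\{f,f'\}(x)$ on germs of holomorphic functions. Let $\mathcal L$ be the space of harmonic functions of degree one on the tangent cone. These are the linear functions on its Euclidean factor $\mathbb R^k$. We need to show that the rank is $k/2$.

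Each $u\in\mathcal L$ is a limit of harmonic functions $u_t$ on the balls $B_6$ at scale $t$. Since $|\nabla u|$ is constant, the Bochner formula gives $\nabla^2u_t\to0$ in $L^2_{loc}$. The functions $u_t'=\langle I_a\nabla u_t,\nabla b_t\rangle$ then satisfy $\nabla u_t'-I_a\nabla u_t\to0$ in $L^2_{loc}$. As $I_a\nabla u_t$ is divergence free, the $u_t'$ differ from harmonic functions by $o(1)$ in $W^{1,2}_{loc}$. They subconverge to a harmonic function whose gradient has constant length. By its expansion in homogeneous functions, this limit lies in $\mathcal L$ up to a constant.

After passing to a subsequence, the $I_a$ therefore make $\mathcal L$ into a quaternionic Hermitian vector space. Its $(1,0)$-part $\mathcal L^{1,0}$ with respect to $I_\zeta$ has dimension $k/2$ and carries a non-degenerate Poisson bracket. This bracket is the $L^1_{loc}$-limit of the brackets of approximating harmonic functions.

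If $f$ is holomorphic near $x$, then its Hessian is bounded. So the rescalings $2^t(f-f(x))$ subconverge to an element of $\mathcal L^{1,0}$, and $\{f,f'\}(x)$ is the bracket of the limits. The rank is thus at most $k/2$.

Conversely, an element of $\mathcal L^{1,0}$ is a limit of harmonic functions $u_t$ with $\bar\partial u_t\to0$ in $L^2_{loc}$. For large $t$ the sets $\{b_t<8\}\cap B_7$ are Stein in $X_\zeta$. H\"ormander's estimate with weight $b_t$ corrects the $u_t$ to holomorphic functions with the same limit. The brackets of these functions are locally uniformly bounded holomorphic functions, so they converge locally uniformly, and in particular at $x$. Applying this to a basis of $\mathcal L^{1,0}$ shows that the rank is at least $k/2$.

The last assertion follows because the loci where the rank is at most a given number are analytic.
\end{proof}

\section{The global Torelli theorem}\label{sec:torelli}

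A compact K\"ahler symplectic variety $X$ is called \emph{primitive} if $H^1(X,\mathcal O_X)=0$ and $H^0(X^{reg},\Omega^2)$ is one dimensional. We use the following results of Bakker-Lehn~\cite{BL}, which need no assumption on $b_2$.

\begin{itemize}
\item The torsion free part of $H^2(X,\mathbb Z)$ carries a pure Hodge structure of weight two, and a quadratic form $q$ of signature $(3,b_2-3)$. The K\"ahler classes form an open subset of the set of positive classes in $H^{1,1}(X,\mathbb R)$.
\item Fix a lattice $\Gamma$. The $\Gamma$-marked primitive symplectic varieties form a possibly non-Hausdorff complex manifold, with charts given by the universal locally trivial deformations. The period map $P$ to
\[
\mathcal D=\{[y]\in\mathbb P(\Gamma_{\mathbb C}):q(y)=0,\ q(y,\bar y)>0\}
\]
is a local biholomorphism.
\item Non-separated points of this space correspond to bimeromorphic varieties. They coincide if their period is Mumford-Tate general.
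\end{itemize}

The domain $\mathcal D$ is connected and simply connected. The Mumford-Tate general periods, which we simply call general, form the complement of countably many proper algebraic subsets. At such a period, every rational tensor fixed by the Hodge circle is $SO(q)$-invariant. For a subset $O\subset\mathcal D$ we write $O^g$ for its set of general points. A \emph{twistor conic} is a curve $\mathcal D\cap\mathbb P(W_{\mathbb C})$, where $W\subset\Gamma_{\mathbb R}$ is a positive three dimensional subspace.

\begin{lemma}\label{lem:lift}
If $m\in\mathfrak M$ has general period, then every twistor conic through $P(m)$ has a continuous lift to $\mathfrak M$ passing through $m$.
\end{lemma}

\begin{proof}
Let $X$ be the corresponding variety, and let $Y\subset X$ be a subvariety of dimension $j>0$. The rational polynomial $\int_Y\alpha^j$ on $H^2(X)$ is fixed by the Hodge circle, and it is positive on K\"ahler classes. So $j$ is even, and the polynomial is a positive multiple of $q(\alpha)^{j/2}$.

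By the singular Demailly-P\u aun criterion of Das-Hacon-P\u aun~\cite{DHP}, a nef class on $X$ with positive volume on every subvariety is K\"ahler. It follows that the K\"ahler cone is a full component of the positive cone. The subspace $W$ defining our conic is therefore spanned by $\operatorname{Re}\sigma$, $\operatorname{Im}\sigma$ and a K\"ahler class.

Apply Theorem~\ref{thm:main} to this class. By the Bochner principle, the holomorphic forms on the regular part of $X_\zeta$ are the parallel forms of type $(j,0)$. The dimensions of these spaces do not depend on $\zeta$, and so by Hodge symmetry every $X_\zeta$ is primitive. We obtain a map $\PP\to\mathfrak M$ through $m$.

The restriction map $H^2(X,\mathbb C)\to H^2(X^{reg},\mathbb C)$ is injective. Indeed, $H^2(X)$ injects into the cohomology of a resolution since the singularities are rational, and no nonzero combination of exceptional divisors is a pullback. So the periods can be computed on $X^{reg}$, where they are $[\sigma]+2\zeta[\omega_1]-\zeta^2[\bar\sigma]$. This parametrizes the given conic.
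\end{proof}

The rest of the argument follows the strategy of Verbitsky~\cite{Ver}, as presented by Huybrechts~\cite{Huy2}.

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
By a general section over $O$ we mean a continuous section of $P$ over $O^g$. Suppose that $O^g$ is connected, as is the case when $O$ is open and connected. Then two general sections that agree at one point agree everywhere, since $P$ is a local homeomorphism and points with general periods are separated.

Let $s$ be a general section over a coordinate ball $B$, and let $y\in\partial B$. We claim that $P$ has a local section near $y$ which agrees with $s$. In the standard affine chart of the quadric centered at $y$, the twistor conics through $y$ are the complex lines spanned by the positive real classes $\alpha$ of type $(1,1)$. For almost every $\alpha$ the corresponding conic $C$ is transverse to $\partial B$ at $y$, and all but countably many of its points are general.

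Let $C_0\subset C\cap B$ be a small half-disk with $y$ on its boundary, and choose $z\in C_0^g$. By Lemma~\ref{lem:lift}, $C$ has a lift through $s(z)$, and this lift agrees with $s$ on the connected set $C_0^g$. Take a local section of $P$, on a small ball $O_y$ centered at $y$, through the value of the lift at $y$. It agrees with $s$ at some points of $C_0^g$, and hence on all of $(O_y\cap B)^g$. This proves the claim.

If two of the balls $O_y$ intersect, then their intersection meets $B$, so the local sections agree at the general points of the intersection. Therefore $s$ extends to a general section over a neighborhood of $\overline B$, and $\partial B\subset P(\mathfrak M)$.

Now let $O$ be any relatively compact coordinate ball, and let $m\in\mathfrak M$ have period $z\in O^g$. We apply the above to the balls $z+\rho(O-z)$, with $\rho$ increasing from $0$ to $1$. We find that $m$ lies on a general section over $O$, and that $O\subset P(\mathfrak M)$. The open set $P(\mathfrak M)$ is therefore closed, and so $P$ is surjective.

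It also follows that the general sections form a locally constant sheaf of sets on $\mathcal D$. This sheaf is constant, since $\mathcal D$ is simply connected. Each point of $\mathfrak M$ determines a global section, by extending a local inverse of $P$. This assignment is locally constant on the connected space $\mathfrak M$, so it is constant. Hence $P$ is injective over $\mathcal D^g$.

Finally, if two points have the same period, then their local sections agree at all nearby general periods. The two points are then non-separated, and the corresponding varieties are bimeromorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio and S. Honda, \emph{Local spectral convergence in $RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem{BGL} B. Bakker, H. Guenancia and C. Lehn, \emph{Algebraic approximation and the decomposition theorem for K\"ahler Calabi-Yau varieties}, Invent. Math. 228 (2022).

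\bibitem{BL} B. Bakker and C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. 790 (2022).

\bibitem{Bea} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

\bibitem{CT} J. Cheeger and G. Tian, \emph{On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay}, Invent. Math. 118 (1994).

\bibitem{CSz} S.-K. Chiu and G. Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler-Einstein metrics}, arXiv:2202.11083.

\bibitem{CGGN} B. Claudon, P. Graf, H. Guenancia and P. Naumann, \emph{K\"ahler spaces with zero first Chern class: Bochner principle, Albanese map and fundamental groups}, J. Reine Angew. Math. 786 (2022).

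\bibitem{DHP} O. Das, C. Hacon and M. P\u aun, \emph{On the 4-dimensional minimal model program for K\"ahler varieties}, Adv. Math. 443 (2024).

\bibitem{DPG1} G. De Philippis and N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).

\bibitem{DPG2} G. De Philippis and N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem{FGS} X. Fu, B. Guo and J. Song, \emph{RCD structures on singular K\"ahler spaces of complex dimension three}, arXiv:2503.08865.

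\bibitem{Fuj} A. Fujiki, \emph{On primitively symplectic compact K\"ahler V-manifolds of dimension four}, in Classification of algebraic and analytic manifolds, Progr. Math. 39, 1983.

\bibitem{Gig} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).

\bibitem{GSS} B. Guo, J. Song and J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem{HSz} M. Hallgren and G. Sz\'ekelyhidi, \emph{Remarks on singular K\"ahler-Einstein metrics}, arXiv:2505.01943.

\bibitem{HS} H.-J. Hein and S. Sun, \emph{Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).

\bibitem{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om and M. Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).

\bibitem{Huy1} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).

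\bibitem{Huy2} D. Huybrechts, \emph{A global Torelli theorem for hyperk\"ahler manifolds (after M. Verbitsky)}, Ast\'erisque 348 (2012).

\bibitem{Jia} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

\bibitem{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem{KS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).

\bibitem{Men} G. Menet, \emph{Global Torelli theorem for irreducible symplectic orbifolds}, J. Math. Pures Appl. 137 (2020).

\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{NO} Y. Namikawa and Y. Odaka, \emph{Canonical torus action on symplectic singularities}, preprint, 2025.

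\bibitem{Pau} M. P\u aun, \emph{Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD spaces}, arXiv:2408.10747.

\bibitem{Var} J. Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).

\bibitem{Ver} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013).

\bibitem{XZ} C. Xu, Z. Zhuang and H. Guenancia, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, arXiv:2606.02401.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
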